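# Singular strata of stationary connections: a single Lipschitz image and the optimal Minkowski constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Yu Wang proved that the quantitative stratum $S^k_\epsilon$ of a stationary connection of energy at most $\Lambda$ is $k$-rectifiable, and that its $r$-neighbourhood has volume at most $C(n,\Lambda,\epsilon)r^{n-k}$. We strengthen both conclusions. The whole stratum lies in one Lipschitz image of $[0,1]^k$, with no exceptional null set and with a uniform Lipschitz bound. For $k\le n-4$ the volume constant is at most $\exp(C(n)(1+\Lambda\epsilon^{k+2-n}))$. For $1\le k\le n-5$ this is optimal up to the value of $C(n)$. The proofs use no Reifenberg theorem.

## 1. Introduction

### Setting

Let $n\ge4$ and $m=n-4$. Let $A$ be a connection on $B_{16}\subset\mathbb R^n$ with compact structure group and $\int_{B_{16}}|F_A|^2\le\Lambda$. Riemannian metrics are treated in §6. For a symmetric matrix $M$ write $M[v]=\langle Mv,v\rangle$. Put
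$$(Q_A)_{il}=\sum_j\langle F_{ij},F_{lj}\rangle,\qquad\text{so that}\quad Q_A[v]=|\iota_vF_A|^2,\quad \operatorname{tr}Q_A=|F_A|^2 .$$
The connection is *stationary* if $4\operatorname{div}Q_A=\nabla\operatorname{tr}Q_A$ in distributions. Then $\theta(x,s)=s^{-m}\int_{B_s(x)}|F_A|^2$ satisfies Price's formula [P]:
$$\theta(x,\rho)-\theta(x,\sigma)=4\int_{B_\rho(x)\setminus B_\sigma(x)}\frac{Q_A[w-x]}{|w-x|^{m+2}}\,dw. \tag{1}$$

We use the definitions of [W]. Fix $\tau=\tau(n)\in(0,\frac12)$, and let $\epsilon,r\in(0,1)$.

A point $x'$ is an *$(\epsilon,s)$-cone tip* if $|\theta(x',2s)-\theta(x',2\epsilon s)|\le\epsilon$. The connection is *$(j,\epsilon)$-symmetric in $B_s(x)$* if there are $(\epsilon,s)$-cone tips $x_0,\dots,x_j\in B_{s/2}(x)$ whose affine span meets $B_{s/10}(x)$, each at distance at least $\tau s$ from the affine span of its predecessors. Set
$$S^k_{\epsilon,r}=\{x\in B_1: A\text{ is not }(k+1,\epsilon)\text{-symmetric in }B_s(x)\text{ for any }s\in[r,1]\}$$
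and $S^k_\epsilon=\bigcap_rS^k_{\epsilon,r}$. The classical stratum is $S^k=\bigcup_\epsilon S^k_\epsilon$.

### Previous results

Cheeger and Naber [CN] introduced quantitative stratification, with volume bounds that lose an arbitrarily small power of $r$. Naber and Valtorta [NV1] removed the loss for harmonic maps and proved rectifiability. For stationary connections, the best result known to me is Wang's.

**Theorem** (Wang [W, §1.3]). *One has $\operatorname{Vol}(B_r(S^k_{\epsilon,r})\cap B_1)\le C(n,\Lambda,\epsilon)r^{n-k}$. The sets $S^k_\epsilon$ and $S^k$ are covered, up to an $\mathcal H^k$-null set, by countably many Lipschitz images of $\mathbb R^k$. At $\mathcal H^k$-almost every point of these sets, all tangent measures are invariant along a common $k$-plane.*

Wang's constant comes from a compactness argument and is not explicit. The Reifenberg theory behind the proof has since been sharpened and extended [Mi, ENV, K]. It still gives rectifiability only up to a null set, as do its recent applications, such as [HXZ, SS].

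### New results

**Theorem A.** *Let $A$ be stationary and $1\le k\le n-1$. There are $L=L(n,\Lambda,\epsilon)$ and $L$-Lipschitz maps $f,f_r:[0,1]^k\to\mathbb R^n$ such that*
$$\overline{S^k_\epsilon}\subset f([0,1]^k),\qquad S^k_{\epsilon,r}\subset B_{Lr}\big(f_r([0,1]^k)\big).$$
*In particular, countably many Lipschitz images of $[0,1]^k$ cover every point of $S^k$, and*
$$\lim_{r\to0}\frac{\operatorname{Vol}(B_r(S^k_\epsilon))}{|B_1^{n-k}|\,r^{n-k}}=\mathcal H^k\big(\overline{S^k_\epsilon}\big). \tag{2}$$

Theorem A implies both Wang's volume bound and his rectifiability statement. It does not follow from them. For example, the compact set $\{0\}\cup\{|z|^{-n/k}z:0\ne z\in\mathbb Z^n\}$ is countable and its $r$-neighbourhood has volume comparable to $r^{n-k}$. It violates (2), and so lies in no Lipschitz image of $[0,1]^k$.

**Theorem B.** *Let $A$ be stationary, $0\le k\le n-1$ and $p=\max\{n-k-2,\,2\}$. Then*
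$$\operatorname{Vol}\big(B_r(S^k_{\epsilon,r})\big)\le \exp\big(C(n)(1+\Lambda\epsilon^{-p})\big)\,r^{n-k}.$$

**Theorem C.** *There are $c,C>0$, depending only on $n$, such that the following hold for $\epsilon\le c$.*

*(a) Let $1\le k\le n-5$ and $\Lambda\ge C\epsilon$. There are a smooth stationary connection of energy at most $\Lambda$, whose structure group is a torus depending only on $n$, and an $r\in(0,1)$ such that*
$$\operatorname{Vol}\big(B_r(S^k_{\epsilon,r})\cap B_1\big)\ge\exp(c\Lambda\epsilon^{-p})\,r^{n-k}.$$

*(b) Let $0\le k\le n-5$ and $\Lambda\ge C$. There are a smooth Yang–Mills connection of energy at most $\Lambda$ and an $r$ for which this volume is at least $e^{c\Lambda}r^{n-k}$.*

I do not claim that the power of $\epsilon$ is optimal for $k=0$, for $k\ge n-4$, or within the smaller class of Yang–Mills connections. The optimal size of $L$ is also left open.

Theorem A is proved with an ordinary differential equation whose vector field satisfies a one-sided Lipschitz bound, with an error that is summable over scales. Theorem B is proved with an entropy identity for the heat flow.

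Several ingredients are borrowed. Lemma 2.2 is a pointwise version of the best-approximation estimate of [NV1, W]. The alternative "the energy drops, or the set is close to a lower-dimensional plane" comes from [NV1, NV2]. Building Lipschitz maps by packing cubes is an idea of Badger and Schul [BS].

Constants $c,C$ depend only on $n$ unless stated otherwise. *Logarithmic measure* means $ds/s$.

## 2. Reduction to a matrix-valued measure

Let $Q$ be a finite, compactly supported measure on $\mathbb R^n$ with values in the nonnegative symmetric matrices. Define
$$q_B(x)=\int_B dQ(w)[w-x],\qquad \omega(x,s)=s^{-m-2}q_{B_s(x)}(x).$$
Let $\lambda_1(x,s)\le\dots\le\lambda_n(x,s)$ be the eigenvalues of $s^{-m}Q(B_s(x))$. We use the following immediate facts without comment:
$$Q(B)[x-x']\le2q_B(x)+2q_B(x'),\qquad q_B(x)\le2q_B(x')+2Q(B)[x-x'],$$
$$q_{B_s(x)}(x')\le t^{m+2}\omega(x',t)\ \text{ if }t\ge s+|x-x'|,\qquad \omega(x,s)\le C\int_s^{2s}\omega(x,t)\frac{dt}t .$$

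**Proposition 2.1.** *Let $A$ be stationary and $Q=\mathbf 1_{B_8}Q_A\,dw$. Put $\delta=c\epsilon^p$ and $T=C(1+\Lambda\epsilon^{-p})$. Every $x\in S^k_{\epsilon,r}$ satisfies:*

1. *$\operatorname{tr}Q(B_s(x))\le C\Lambda s^m$ for all $s>0$;*
2. *$\int_0^\infty\omega(x,s)\frac{ds}s\le C\Lambda$;*
3. *the set $\{s\in[r,1]:\lambda_{k+1}(x,s)<\delta\}$ has logarithmic measure at most $T$.*

*Proof.* Items 1 and 2 follow from (1), since by Fubini
$$\int_0^\infty\omega(x,s)\frac{ds}s=\frac1{m+2}\int\frac{dQ[w-x]}{|w-x|^{m+2}}.$$

Let $s\in[r,1]$. Let $e_1,\dots,e_{k+1}$ be orthonormal eigenvectors for the lowest eigenvalues of $Q(B_{4s}(x))$, and let $V$ be their span. Fix $\tau_1\in(\tau,\frac12)$, and put $z_0=x$ and $z_i=x+\tau_1se_i$.

For small $c$, any points $x_i\in B_{cs}(z_i)$ meet the geometric requirements of $(k+1,\epsilon)$-symmetry. Hence one of the discs $\Delta=B_{cs}(z_i)\cap(x+V)$ contains no cone tip. For every $x'\in\Delta$,
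$$\epsilon<|\theta(x',2s)-\theta(x',2\epsilon s)|\le C\int_{\epsilon s<|w-x'|<3s}\frac{dQ[w-x']}{|w-x'|^{m+2}}. \tag{3}$$
Here $w\in B_{4s}(x)$, and $dQ[w-x']\le2\,dQ[w-x]+s^2\sum_idQ[e_i]$. For every $w$,
$$\int_{\Delta\cap\{\epsilon s<|w-x'|<3s\}}|w-x'|^{-m-2}\,d\mathcal H^{k+1}(x')\le C\epsilon^{1-p}s^{k-m-1}.$$
For $k\le m$ this follows by summing over dyadic annuli. For $k>m$, first bound the integrand by $(3s)^{k-m}|w-x'|^{-k-2}$.

Averaging (3) over $\Delta$ now gives
$$\omega(x,4s)+\lambda_{k+1}(x,4s)\ge2\delta .$$
So the set in item 3 lies in $[r,4r]\cup\{s:\omega(x,s)>\delta\}$, and item 2 finishes the proof. ∎

**Lemma 2.2.** *Let $\lambda>0$, and suppose that $Q(B)$ has at most $j$ eigenvalues below $\lambda$. Then there is an affine subspace $\Sigma$ of dimension at most $j$ with $\lambda\operatorname{dist}(x,\Sigma)^2\le q_B(x)$ for all $x\in\mathbb R^n$.*

*Proof.* The nonnegative quadratic polynomial $q_B$ has a minimum point $b$, and $q_B(x)=q_B(b)+Q(B)[x-b]$. Take $\Sigma$ to be $b$ plus the span of the eigenvectors with eigenvalue below $\lambda$. ∎

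**Lemma 2.3.** *Let $M\ge0$ have at most $k$ eigenvalues below $\delta$. Suppose $M\le\zeta\le\delta/4$ on a $k$-dimensional subspace $V$. Then $M\ge\delta/4$ on $V^\perp$, and for all $e$,*
$$\delta\operatorname{dist}(e,V)^2\le8\big(M[e]+\zeta|e|^2\big).$$

*Proof.* Use the seminorm $\|v\|=M[v]^{1/2}$. If $u\perp V$ is a unit vector, then $V\oplus\mathbb Ru$ contains a unit vector of seminorm at least $\sqrt\delta$. Hence $\|u\|\ge\sqrt\delta-\sqrt\zeta\ge\sqrt\delta/2$. Finally, the component $e^\perp$ of $e$ in $V^\perp$ satisfies $\|e^\perp\|\le\|e\|+\sqrt\zeta|e|$. ∎

## 3. Proof of Theorem A

Let $1\le k\le n-1$. Call a map $\psi$ *expanding* if $|\psi(x)-\psi(x')|\ge|x-x'|$. For a finite set $F\subset\mathbb R^n$, let $\mathcal R(F)$ be the least radius of a closed ball in $\mathbb R^k$ into which $F$ has an expanding map. Put $\mathcal R(\emptyset)=0$.

If $F=F_1\cup\dots\cup F_N$, then
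$$\mathcal R(F)\le C(n)N^{1/k}\big(\max_i\mathcal R(F_i)+\operatorname{diam}F\big). \tag{4}$$
To see this, make the $F_i$ disjoint and centre their images at distinct nodes of a cubic grid of spacing $2\max_i\mathcal R(F_i)+\operatorname{diam}F$.

**Proposition 3.1.** *Let $E\subset B_1$ be $r$-separated. Suppose that every $x\in E$ satisfies*
$$\operatorname{tr}Q(B_s(x))\le s^m\ \ (s>0),\qquad\int_0^\infty\omega(x,s)\frac{ds}s\le1,\qquad\lambda_{k+1}(x,s)\ge\delta\ \ (r\le s\le1). \tag{5}$$
*Then $\mathcal R(E)\le C(n,\delta)$.*

In §§3.1–3.2, constants may depend on $n$ and $\delta$.

### 3.1. Flattening by a flow

**Lemma 3.2.** *There are $\alpha,C_0>0$ with the following property. Let $F$ be a finite set of diameter at most $1$ whose points satisfy (5). Suppose that each $x\in F$ has a dyadic radius $\sigma_x\in[r,\frac12]$ with*
$$\int_{\sigma_x}^{10}\omega(x,s)\frac{ds}s\le\alpha^2,\qquad\lambda_k(x,10s)\le\alpha^2\ \text{ for all dyadic }s\in[\sigma_x,1].$$
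*Then there is a map $g:F\to\overline B{}^k_2$ such that $|x-x'|\le C_0|g(x)-g(x')|$ whenever $|x-x'|\ge\max(\sigma_x,\sigma_{x'})$.*

*Proof.* Fix $\chi\in C_c^\infty(B_3)$ with $0\le\chi\le1$ and $\chi=1$ on $B_2$. Put $s=e^{-t}$ and $K=8/\delta$, and consider
$$\frac{dy}{dt}=Kb(y,s),\qquad b(y,s)=s^{-m}\int\chi^2\Big(\frac{w-y}s\Big)\,dQ(w)\,(w-y). \tag{6}$$
For each $x\in F$ we find a solution that starts on a common $k$-plane and follows $x$ down to scale $\sigma_x$. Its starting point will be $g(x)$.

*Step 1: approximate kernels.* Fix $x_0\in F$. Let $V_0$ be the span of the lowest $k$ eigenvectors of $Q(B_{10}(x_0))$.

Now let $x\in F$, and write $s_j=2^{-j}$ and $\sigma_x=s_J$. For $1\le j\le J$, let $V_j$ be the span of the lowest $k$ eigenvectors of $Q(B_{10s_j}(x))$. Then
$$s_j^{-m}Q(B_{4s_j}(x))\le C\alpha^2\quad\text{on }V_j,\qquad 0\le j\le J.$$
Let $\Pi_j$ be the orthogonal projection onto $V_j$, and let $N_j=I-\Pi_j$. Lemma 2.3, applied to $s_{j+1}^{-m}Q(B_{s_{j+1}}(x))$, gives $|\Pi_j-\Pi_{j+1}|\le C\alpha$. Also
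$$Q(B_1(x))[x-x_0]\le C\omega(x,1)+C\omega(x_0,2)\le C\alpha^2,$$
so the same lemma gives $|N_0(x-x_0)|\le C\alpha$.

*Step 2: a trajectory that follows $x$.* For $Y=(y-x)/s$, equation (6) reads
$$\dot Y=(I-KM)Y+h,\qquad M=s^{-m}\!\int\chi^2\,dQ,\qquad h=Ks^{-m-1}\!\int\chi^2\,dQ\,(w-x), \tag{7}$$
with $\chi$ evaluated at $(w-y)/s$. Put $t_j=j\log2$. We solve (7) on $[0,t_J]$ with the boundary conditions
$$N_0Y(0)=N_0(x_0-x),\qquad\Pi_JY(t_J)=0. \tag{8}$$

First freeze $M$ and $h$ by evaluating them at $y=x+s\widetilde Y(t)$, where $\widetilde Y$ is continuous and $|\widetilde Y|\le1$. Then
$$s^{-m}Q(B_s(x))\le M\le s^{-m}Q(B_{4s}(x))\le C.$$
By Cauchy–Schwarz, $|h|^2\le C\omega(x,4s)$, so $\int|h|^2dt\le C\alpha^2$.

On $[t_j,t_{j+1}]$ we have $M\le C\alpha^2$ on $V_j$. Hence $|M\Pi_j|\le C\alpha$, and Lemma 2.3 gives $KN_jMN_j\ge2N_j$.

Let $\mathcal S(t)$ interpolate linearly between the values $\mathcal S(t_j)=\Pi_j-N_j$. Then $|\mathcal S|\le1$ and $|\dot{\mathcal S}|\le C\alpha$. On $[t_j,t_{j+1}]$,
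$$\mathcal S(I-KM)=\Pi_j-N_j+KN_jMN_j+O(\alpha),$$
and the main term on the right is at least $I$. For small $\alpha$, every solution of the frozen equation therefore satisfies
$$\frac d{dt}\mathcal S[Y]\ge|Y|^2-2|h|^2 .$$
Under (8), $\mathcal S[Y]\le0$ at $t_J$ and $\mathcal S[Y]\ge-|N_0Y(0)|^2$ at $0$. Thus
$$\int_0^{t_J}|Y|^2dt\le|N_0Y(0)|^2+2\int_0^{t_J}|h|^2dt\le C\alpha^2. \tag{9}$$

The first inequality in (9) shows that the homogeneous problem has only the zero solution. Since (8) consists of $n$ linear conditions, the frozen problem has a unique solution.

By (7) and (9), $\|Y\|_{H^1}\le C\alpha$. As $t_J\ge\log2$, this gives $\sup|Y|\le C\alpha\le\frac14$. The map $\widetilde Y\mapsto Y$ is thus a compact self-map of the closed unit ball of $C([0,t_J];\mathbb R^n)$. It is continuous by uniqueness. Schauder's theorem gives a solution $Y_x$ of (7)–(8) that satisfies (9) and $|Y_x|\le\frac14$.

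Put $y_x=x+sY_x$ and $g(x)=y_x(0)-x_0\in V_0\cong\mathbb R^k$. Then $|g(x)|\le2$.

*Step 3: comparison of trajectories.* Differentiating $b$ and completing the square gives the key inequality
$$\begin{aligned}\langle\partial_vb(y,s),v\rangle&=-s^{-m}\!\int\chi^2\,dQ[v]-2s^{-m-1}\!\int\chi\,(\nabla\chi\cdot v)\,\langle dQ\,(w-y),v\rangle\\&\le s^{-m-2}\!\int(\nabla\chi\cdot v)^2\,dQ[w-y]\le C\,\omega(y,3s)\,|v|^2 .\end{aligned}$$

Let $D=|x-x'|\ge\max(\sigma_x,\sigma_{x'})$ and $s\in[D,1]$. A point $y$ on the segment from $y_x$ to $y_{x'}$ has $|y-x|\le2s$, and
$$\omega(y,3s)\le C\omega(x,5s)+C\frac{|y-x|^2}{s^2}\le C\Big(\omega(x,5s)+|Y_x|^2+|Y_{x'}|^2+\frac{D^2}{s^2}\Big).$$
By (5) and (9), the right side has integral at most $C$ over $0\le t\le\log(1/D)$.

Gronwall's inequality gives $|y_x-y_{x'}|\le C|g(x)-g(x')|$ at $s=D$. At that scale $|y_x-y_{x'}|\ge D/2$, since $|Y_x|,|Y_{x'}|\le\frac14$. ∎

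### 3.2. Proof of Proposition 3.1

Fix $\alpha$ and $C_0$ from Lemma 3.2. We choose a large $H\ge\max(10,1/\alpha)$, then a small $\gamma$, then a small $\eta\le H^{-m-2}$. All three depend only on $n$ and $\delta$.

For real $U$, let $\Phi(U)$ be the supremum of $\mathcal R(F)/s$ over all $s\in(0,1]$ and $F\subset E$ such that
$$\operatorname{diam}F\le s,\qquad\int_0^{4Hs}\omega(x,t)\frac{dt}t\le U\quad\text{for all }x\in F.$$
It is finite, because $E$ is finite and $\mathcal R(F)=0$ when $s<r$. It vanishes for $U<0$. We will prove
$$\Phi(U)\le\tfrac12\Phi(U)+C\big(\Phi(U-\eta)+1\big). \tag{10}$$
Iterating (10) bounds $\Phi(1)$. The proposition then follows from (4), after splitting $E$ into boundedly many sets of diameter at most $1$.

Take an admissible pair $(F,s)$ with $s\ge r$, and rescale so that $s=1$. This preserves (5), with $r/s$ renamed $r$.

For $x\in F$, let $\rho(x)$ be the largest $\rho\in\{1,\frac12,\frac14,\dots\}$ for which at least one of the following holds:
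$$\text{(a) }\int_\rho^{10}\omega(x,s)\frac{ds}s>\alpha^2,\qquad\text{(b) }\lambda_k(x,10\rho)>\alpha^2,\qquad\text{(c) }\rho<Hr.$$
Put $F_x=F\cap\overline B_{2\rho(x)}(x)$.

**Claim.** *$\mathcal R(F_x)\le\nu\rho(x)$, where $\nu=C(n)\gamma^{1/k}\Phi(U)+C(H,\gamma)\big(\Phi(U-\eta)+1\big)$.*

Write $\rho=\rho(x)$. If (c) holds, then $F_x$ has at most $C(H)$ points and (4) suffices. So assume $\rho\ge Hr$.

Call $x'\in F_x$ *pinched* if $\int_\rho^{4H}\omega(x',s)\frac{ds}s\le\eta$. The other points satisfy $\int_0^\rho\omega(x',s)\frac{ds}s\le U-\eta$. Split them into $C(H)$ sets of diameter at most $\rho/(4H)$. By (4), they form a set with $\mathcal R\le C(H)(\Phi(U-\eta)+1)\rho$.

It remains to treat the pinched points.

*Case 1: $\lambda_k(x,H\rho)\ge H^{-2m-2}$.* Apply Lemma 2.2 to $B_{H\rho}(x)$. It gives a subspace $\Sigma$ of dimension at most $k-1$ such that every pinched $x'$ satisfies
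$$\operatorname{dist}(x',\Sigma)^2\le C(H)\rho^2\omega(x',2H\rho)\le C(H)\eta\rho^2\le\gamma^2\rho^2,$$
provided $\eta$ is small.

The pinched points therefore split into at most $C(n)\gamma^{1-k}$ sets of diameter at most $\gamma\rho$. Each has $\mathcal R\le\Phi(U)\gamma\rho$. By (4), their union has
$$\mathcal R\le\big(C(n)\gamma^{1/k}\Phi(U)+C(\gamma)\big)\rho.$$

*Case 2: $\lambda_k(x,H\rho)<H^{-2m-2}$.* We show that no point is pinched. There is a $k$-dimensional subspace $V$ on which
$$s^{-m}Q(B_s(x))\le H^{-2}\qquad\text{for }\rho/H\le s\le H\rho. \tag{11}$$
In particular (b) fails. Suppose $x'$ is pinched, and put $e=x-x'$. At the scale $s=\rho/H\ge r$,
$$s^{-m}Q(B_s(x))[e]\le2s^2+CH^m\rho^2\omega(x',3\rho)\le CH^{-2}\rho^2 .$$
Lemma 2.3 gives $\operatorname{dist}(e,V)\le C\rho/H$.

By (5) and (11), the quantity $s^{-m}Q(B_s(x))[e]$ is then at most $CH^{-2}\rho^2$ for $\rho\le s\le H\rho$. It is at most $4\rho^2$ for every $s$. Hence
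$$\int_\rho^{10}\omega(x,s)\frac{ds}s\le\int_\rho^{10}\Big(C\omega(x',3s)+2s^{-m-2}Q(B_s(x))[e]\Big)\frac{ds}s\le CH^{-2},$$
with $C$ independent of $H$. For large $H$, (a) also fails. This contradicts the definition of $\rho$.

Applying (4) to the union of the pinched and unpinched points proves the claim.

*Gluing.* If some $\rho(x)\ge\frac12$, then $F=F_x$ and $\mathcal R(F)\le\nu$. Otherwise Lemma 3.2 applies with $\sigma_x=2\rho(x)$.

Choose points $x_1,x_2,\dots$ of $F$ successively, each time taking a point of largest $\rho$ outside the preceding sets $F_{x_i}$. The $F_{x_i}$ cover $F$, and $D_{ij}:=|x_i-x_j|>\max(\sigma_{x_i},\sigma_{x_j})$ for $i\neq j$.

Let $\psi_i:F_{x_i}\to\overline B{}^k_{\nu\rho(x_i)}$ be expanding. Assign each $x\in F$ to one $F_{x_i}$ containing it, and put
$$\psi(x)=C_0(\nu+3)\,g(x_i)+\psi_i(x).$$
If $x$ and $x'$ are assigned to different indices $i$ and $j$, then
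$$|\psi(x)-\psi(x')|\ge(\nu+3)D_{ij}-\nu D_{ij}=3D_{ij}\ge|x-x'| .$$
So $\psi$ is expanding, and $\mathcal R(F)\le(2C_0+1)(\nu+3)$. Choosing $\gamma$ with $(2C_0+1)C(n)\gamma^{1/k}\le\frac12$ proves (10). ∎

### 3.3. Conclusion

Take $Q,\delta,T$ from Proposition 2.1 and put $r'=e^{T+1}r$. If $r'\ge1$, we can take $f_r\equiv0$.

Otherwise let $x\in S^k_{\epsilon,r}$ and $s\in[r',1]$. The interval $[e^{-T-1}s,s]$ contains a scale at which $\lambda_{k+1}(x,\cdot)\ge\delta$. Hence $\lambda_{k+1}(x,s)\ge\delta e^{-m(T+1)}$.

After dividing $Q$ by $C\Lambda$, Proposition 3.1 applies to a maximal $r'$-separated subset $E$ of $S^k_{\epsilon,r}$. It gives an expanding map $\psi:E\to[-R,R]^k$ with $R=R(n,\Lambda,\epsilon)$. The inverse of $\psi$ is $1$-Lipschitz, and it extends to the cube by Kirszbraun's theorem. Rescaling the cube gives $f_r$.

Letting $r\to0$ and applying Arzelà–Ascoli gives $f$.

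Finally, (2) follows from [F, 3.2.39]: a closed set that is a Lipschitz image of a bounded subset of $\mathbb R^k$ has $k$-dimensional Minkowski content equal to its $\mathcal H^k$-measure. ∎

## 4. Proof of Theorem B

Theorem B follows by applying the next proposition to $Q/\delta$ and a maximal $r$-separated subset of $S^k_{\epsilon,r}$, with $Q$ and $\delta$ from Proposition 2.1.

**Proposition 4.1.** *Let $E\subset B_1$ be $r$-separated. Suppose that, for every $x\in E$, we have $\int_0^\infty\omega(x,s)\frac{ds}s\le T$ and the set $\{s\in[r,1]:\lambda_{k+1}(x,s)<1\}$ has logarithmic measure at most $T$. Then $\#E\le e^{C(1+T)}r^{-k}$.*

Let $Z$ be a standard Gaussian vector in $\mathbb R^n$.

**Lemma 4.2.** *Let $E\subset B_1$ be nonempty and $r$-separated. Let $\Sigma(y,s)$, for $y\in\mathbb R^n$ and $s\in[r,1]$, be any Borel family of affine subspaces of dimension at most $k$. Then*
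$$\log\#E\le k\log\frac1r+C+2\max_{x\in E}\ \mathbb E\int_r^1\frac{\operatorname{dist}(x,\Sigma(x+sZ,s))^2}{s^2}\,\frac{ds}s .$$

*Proof.* Let $X$ be uniform on $E$ and independent of $Z$. Let $u_t$ be the density of $Y_t=X+\sqrt t\,Z$. Put
$$h(t)=-\int u_t\log u_t,\qquad J(t)=\int\frac{|\nabla u_t|^2}{u_t}=-\int u_t\,\Delta\log u_t .$$
We use the classical heat-flow identities (see [V])
$$h'=\tfrac12J,\qquad J'=-\int u_t\,|\nabla^2\log u_t|^2,$$
where the norm is Hilbert–Schmidt.

Direct differentiation gives $t\nabla^2\log u_t(y)=\Gamma-I$, where $\Gamma=t^{-1}\operatorname{Cov}(X\mid Y_t=y)\ge0$. Hence $0\le tJ\le n$, and $G=h-\frac t2J$ satisfies
$$s\frac d{ds}G(s^2)=\mathbb E\,|I-\Gamma|^2 .$$

Let $t=s^2$, and let $\pi$ be the orthogonal projection onto the normal space of $\Sigma(Y_t,s)$. Then
$$|I-\Gamma|^2\ge2\langle I-\Gamma,\pi\rangle-|\pi|^2\ge n-k-2\operatorname{tr}(\pi\Gamma).$$
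The quantity $s^2\operatorname{tr}(\pi\Gamma)$ is the conditional variance of $\pi X$ given $Y_t$. It is therefore at most $\mathbb E[\operatorname{dist}(X,\Sigma(Y_t,s))^2\mid Y_t]$. Integrating,
$$G(1)-G(r^2)\ge(n-k)\log\frac1r-2\,\mathbb E\int_r^1\frac{\operatorname{dist}(X,\Sigma(X+sZ,s))^2}{s^2}\frac{ds}s .$$

Since $Y_1$ has bounded second moment, $G(1)\le h(1)\le C$. Separation gives $u_{r^2}\le Cr^{-n}/\#E$, so $G(r^2)\ge\log\#E+n\log r-C$. The lemma follows. ∎

*Proof of Proposition 4.1.* Call $s\in[r,1]$ *good* for $x\in E$ if $\lambda_{k+1}(x,s)\ge1$ and $\omega(x,s)\le1$. The other scales are *bad*. They have logarithmic measure at most $2T$.

Put $\rho_j=2^jr$ for $j\ge0$. Consider pairs $(a,\sigma)$ with $a\in E$ and $\sigma\in\{\rho_j\}\cap[r,2]$. Call such a pair an *anchor* in either of the following cases.

- $\sigma=r$. We then put $\Sigma_{a,\sigma}=\{a\}$.
- $\sigma>r$, and there is an affine subspace $\Sigma_{a,\sigma}$ of dimension at most $k$ (fix one) with
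$$\operatorname{dist}(a,\Sigma_{a,\sigma})\le\sigma,\qquad\operatorname{dist}(\cdot,\Sigma_{a,\sigma})^2\le2^m\sigma^{-m}q_{B_\sigma(a)}(\cdot). \tag{12}$$

If $s$ is good for $x$ and $\rho_j\in[s,2s)$, then $(x,\rho_j)$ is an anchor, by Lemma 2.2 applied to $B_s(x)$.

Let $K=8n$. Given $(y,s)$, choose the first anchor, in a fixed ordering, that maximizes
$$K\log\sigma-\frac{(|y-a|+\sigma)^2}{s^2},$$
and let $\Sigma(y,s)$ be its subspace.

Fix $x\in E$ and $z\in\mathbb R^n$. Put $R=|z|+2$ and $R'=8(R+K)$. Since $\mathbb E\,e^{(|Z|+2)^2/4}<\infty$, Lemma 4.2 reduces the proposition to the bound
$$\int_r^1\frac{\operatorname{dist}(x,\Sigma(x+sz,s))^2}{s^2}\frac{ds}s\le C(1+T)e^{R^2/4}. \tag{13}$$

For each $s$, let $(a,\sigma)$ be the anchor chosen at $y=x+sz$, and put $D=|x-a|+\sigma$. Then $B_\sigma(a)\subset B_D(x)$ and $\operatorname{dist}(x,\Sigma_{a,\sigma})\le D$. We split the scales into three classes.

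*Good scales.* Put $d=(|y-a|+\sigma)/s$. Comparison with the anchor $(x,\rho_j)$, $\rho_j\in[s,2s)$, gives
$$d^2\le R^2+K\log(\sigma/s)\le R^2+Kd .$$
Thus $d\le R+K$, $D\le R's$ and $s/\sigma\le e^{R^2/K}$.

If $\sigma>r$, then (12) bounds the integrand of (13) by $2^mR'^{\,m+2}e^{R^2/8}\omega(x,R's)$. If $\sigma=r$, the integrand is at most $R'^2$, and $s$ lies in $[r,re^{R^2/K}]$. Both contributions are bounded by the right side of (13).

*Bad scales with $D\le R's$.* These contribute at most $2TR'^2$.

*Scales with $D>R's$.* For $\rho\ge r$, let $g(\rho)$ be the largest $\sigma'$ among anchors $(a',\sigma')$ with $|x-a'|+\sigma'\le\rho$. The function $g$ is nondecreasing, and $r\le g(\rho)\le\min(\rho,2)$.

We have $s|z|\le D/8$ and $\sigma\le g(D)$. Comparison with an anchor realizing $g(D/2)$ gives
$$K\log\frac{g(D)}{g(D/2)}\ge\Big(\frac{49}{64}-\frac{25}{64}\Big)\frac{D^2}{s^2}\ge\frac{D^2}{3s^2}.$$
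Suppose $D\in[\rho_j,\rho_{j+1})$, so that $j\ge1$. Put $\ell_j=\log\big(g(\rho_{j+1})/g(\rho_{j-1})\big)$. Then $R'^2\le D^2/s^2\le3K\ell_j$, and in particular $\ell_j\ge2\log4$. The scales corresponding to this $j$ contribute at most
$$\int_{\rho_j/\sqrt{3K\ell_j}}^\infty4\rho_j^2\,\frac{ds}{s^3}=6K\ell_j .$$

The interval $I_j=\big(g(\rho_{j-1}),\,g(\rho_{j+1})/4\big]\subset[r,1]$ consists of bad scales. Indeed, a good scale $s'\in I_j$ would satisfy $s'\le\rho_{j-1}$, and its anchor would force $g(\rho_{j-1})\ge s'$.

The logarithmic length of $I_j$ is at least $\ell_j/2$, and each scale lies in at most two of these intervals. So the relevant $\ell_j$ sum to at most $8T$. This proves (13). ∎

## 5. Proof of Theorem C

### 5.1. Part (b)

Write $\mathbb R^n=\mathbb R^4_v\times\mathbb R^{n-4}$, and let $\Pi$ be the projection onto $\mathbb R^4$. The pullback of the standard $SU(2)$ instanton of scale $\lambda$ is a smooth Yang–Mills connection with
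$$Q_A=\text{const}\cdot\lambda^4(\lambda^2+|v|^2)^{-4}\,\Pi .$$
Take the product of these connections over $\lambda=2^{-j}$, $0\le j\le J$. The structure group is $SU(2)^{J+1}$ and the energy is at most $C(J+1)$.

Put $r=2^{-J}$. For $s\in[r,1]$ we have $Q_A\ge cs^{-4}\Pi$ on $\{|v|\le3s\}$. By (1), $\theta(x',2s)-\theta(x',s)\ge c$ whenever $|\Pi x'|\le s/2$. For small $\epsilon$, no such $x'$ is a cone tip. Hence $\{v=0\}\cap B_1\subset S^k_{\epsilon,r}$.

The volume in question is thus at least $cr^4\ge c\,2^Jr^{n-k}$. Take $J$ comparable to $\Lambda$. ∎

### 5.2. Prescribing $Q_A$

**Lemma 5.1.** *Let $d\ge3$. Let $P$ be a smooth symmetric matrix field near a closed ball in $\mathbb R^d$, with $0<P<\frac12(\operatorname{tr}P)I$. Then $P=Q_A$ on the ball for a smooth connection $A$ whose structure group is a torus depending only on $d$.*

*Proof.* We first solve $(\operatorname{tr}G)G-G^2=P$ with $G>0$.

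Let $p_i$ be the eigenvalues of $P$ at a point. The function $\sum_{i<j}e^{x_i+x_j}-\sum_ip_ix_i$ has positive definite Hessian. It tends to $+\infty$ along every ray. Indeed, if $x\ne0$ and $x_i+x_j\le0$ for all $i\ne j$, then the inequalities $0<p_i<\sum_{j\ne i}p_j$ give $\sum p_ix_i<0$. So the function has a unique critical point. This yields the unique positive solution $g_i=e^{x_i}$ of $g_i\sum_{j\ne i}g_j=p_i$.

Since $p_i-p_j=(g_i-g_j)\sum_{l\ne i,j}g_l$, any positive solution $G$ has the same eigenspaces as $P$. Hence $G$ exists and is unique.

At a diagonal $G>0$, the differential of $G\mapsto(\operatorname{tr}G)G-G^2$ is invertible on diagonal matrices, by the Hessian above. It multiplies the off-diagonal entry $(i,j)$ by $\sum_{l\ne i,j}g_l>0$. So $G$ depends smoothly on $P$.

Extend $G$ from the ball to a metric on a sphere. Nash's theorem [N] embeds every closed smooth Riemannian $d$-manifold smoothly and isometrically in a Euclidean space of dimension depending only on $d$. Thus $G=\sum_ad\phi^a\otimes d\phi^a$ on the ball.

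The abelian connection with components $A^{ab}=\phi^a\,d\phi^b$, $a<b$, has curvature components $d\phi^a\wedge d\phi^b$. Expanding gives $Q_A=(\operatorname{tr}G)G-G^2=P$. ∎

### 5.3. A stationary building block

Let $1\le k\le n-5$ and $N=n-k-1\ge4$, so that $p=N-1$. Use coordinates $(t,v)\in\mathbb R^2\times\mathbb R^N$, and put $\rho=|v|$.

Split a vector as $\xi=(\xi_t,\xi_v)$. Let $\xi_\rho=\xi_v\cdot v/\rho$, and let $\xi_v^\perp$ be the part of $\xi_v$ orthogonal to $v$. Consider fields
$$P[\xi]=h|\xi_t|^2+2(\mathbf c\cdot\xi_t)\xi_\rho+a\,\xi_\rho^2+b\,|\xi_v^\perp|^2,\qquad4\mu:=\operatorname{tr}P=2h+a+(N-1)b,$$
whose coefficients depend only on $(t,\rho)$. The stationarity equation $\operatorname{div}P=\nabla\mu$ is
$$\nabla_t(\mu-h)=\rho^{1-N}\partial_\rho(\rho^{N-1}\mathbf c),\qquad\partial_\rho(\mu-a)=\operatorname{div}_t\mathbf c+\frac{(N-1)(a-b)}\rho .$$
After eliminating $b$, the second equation becomes
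$$\partial_\rho\big(\rho^N(\mu-a)\big)=\rho^N\operatorname{div}_t\mathbf c+\rho^{N-1}\big(2h+(N-4)\mu\big).$$

Let $0\le\eta\le1$, and let $\ell(t)>0$ be smooth with $|\nabla\ell|^2+\ell|\nabla^2\ell|\le\eta^2$. Put $u=\rho/\ell$. Define the field $P_{\ell,\eta}$ by
$$W=\rho^{N-4}(1-e^{-u^4}),\qquad\alpha=4\ell^{-4}e^{-u^4},\qquad h=4\eta^2(1+u^2)\alpha,$$
$$\mathcal I=\int_0^\rho\big(\sigma\Delta_tW+(N-2)\sigma^{N-1}h\big)(t,\sigma)\,d\sigma,$$
$$\mu=h+\rho^{1-N}\partial_\rho W,\qquad\mathbf c=\rho^{1-N}\nabla_tW=-u\alpha\nabla\ell,\qquad a=\alpha+h-\rho^{-N}\mathcal I,$$
with $b$ determined by the trace.

Since $\rho\,\partial_\rho W=(N-4)W+\rho^N\alpha$, we have $\rho^N(\mu-a)=(N-4)W+\mathcal I$. Both stationarity equations follow.

The functions $h,a,b$ and $\mathbf c/\rho$ are smooth in $(t,\rho^2)$, and $a=b=4\ell^{-4}+2h/N$ at $\rho=0$. So $P_{\ell,\eta}$ is smooth across $v=0$.

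The integrand of $\mathcal I$ has absolute value at most $C\eta^2\ell^{-4}\sigma^{N-1}e^{-(\sigma/\ell)^4/2}$. Hence, for some $C_1\ge1$,
$$\mu\ge\alpha,\qquad|\mathbf c|^2\le\tfrac14\alpha h,\qquad|a-\alpha|+2h\le C_1\eta^2\ell^{N-4}(\rho+\ell)^{-N}. \tag{14}$$

### 5.4. Part (a)

*The snowflake.* Fix a small $\beta=\beta(n)$, specified below. Let $\mathcal K\subset B^2_{1/4}$ be a von Koch curve with a sufficiently small angle. It has two standard properties:

- for all $t\in\mathcal K$ and $s>0$, the set $\mathcal K\cap B_s(t)$ lies within $\beta s$ of a line;
- $\dim_H\mathcal K>1+\gamma$ for some $\gamma>0$, so $|B_r(\mathcal K)|\ge cr^{1-\gamma}$ for $r\le1$.

Let $r\le\frac14$. Choose a smooth function $d$ on $\mathbb R^2$ with
$$c_0\big(\operatorname{dist}(t,\mathcal K)+r\big)\le d(t)\le\operatorname{dist}(t,\mathcal K)+r,\qquad|\nabla d|^2+d|\nabla^2d|\le1 .$$
One can take a small multiple of Whitney's regularized distance from $(t,r)$ to $\mathcal K\times\{0\}\subset\mathbb R^3$.

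*The field.* Put $A_1=2^{N+2}C_1$, $\eta_*=(2A_1)^{-1/2}$ and $\kappa=16\epsilon/(c_0\beta)$. For small $\epsilon$ we have $\kappa\le\eta_*\le\frac13$. Let $\eta_j=2^j\kappa$ and $\ell_j=\eta_jd$. Let $J$ be the largest index with $\eta_J\le\eta_*$. On $\{|t|,|v|<17\}$ define
$$P=P_{\ell_0,\eta_0}+A_1\kappa^2\sum_{j=0}^J2^{-j(N-4)}P_{\ell_j,\eta_j}+A_2\kappa^{N-2}\sum_\lambda P_{\lambda,0}.$$
Here $\lambda$ runs over the powers of $2$ in $[c_0\eta_*r/2,\,34]$, and $A_2$ is a large dimensional constant. The two sums serve to restore positivity.

From now on $h,\mathbf c,a,b,\mu,\alpha$ denote the corresponding weighted sums. The first two inequalities of (14) persist, the second by Cauchy–Schwarz.

*Positivity.* Put $\Psi=\kappa^2\ell_0^{N-4}(\rho+\ell_0)^{-N}$. By (14),
$$|a-\alpha|+2h\le C_1\Big(1+A_1\sum_j\eta_j^2\Big)\Psi\le2C_1\Psi .$$
On the other hand $\alpha\ge4C_1\Psi$, as follows.

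- If $\rho\le\ell_J$, take the least $j$ with $\rho\le\ell_j$. Then $\ell_j\le2(\rho+\ell_0)$, and $\alpha\ge A_1\kappa^2\ell_0^{N-4}\ell_j^{-N}\ge4C_1\Psi$.
- If $\rho>\ell_J$, then $\ell_0\le2\kappa\rho/\eta_*$, so $\Psi\le C\kappa^{N-2}\rho^{-4}$. The term with $\lambda\in[\rho,2\rho)$ gives $\alpha\ge A_2\kappa^{N-2}(2\rho)^{-4}$. This suffices for large $A_2$.

Thus $|a-\alpha|+2h\le\alpha/2$. It follows that $a\ge\alpha/2$, that $a+2h\le\frac32\mu$, and that $\frac{5\mu}{2(N-1)}\le b\le\frac43\mu$.

Together with $h>0$ and $|\mathbf c|^2\le\alpha h/4$, these inequalities give $0<P<2\mu I=\frac12(\operatorname{tr}P)I$ and
$$P[\xi]\ge c\,\alpha|\xi_v|^2+c\,\mu|\xi_v^\perp|^2 . \tag{15}$$

Apply Lemma 5.1 to $A_3\epsilon P$, where $A_3$ is a large dimensional constant. Pull the connection back to $\mathbb R^n=\mathbb R^2_t\times\mathbb R^N_v\times\mathbb R^{k-1}_z$. This gives a smooth stationary connection $A$ on $B_{16}$.

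Each building block satisfies
$$\int_{|v|<16}\mu\,dv=|S^{N-1}|\,W(t,16)+\int_{|v|<16}h\,dv\le C .$$
Summing the weights, we obtain
$$\int_{B_{16}}|F_A|^2\le C_2\Big(\epsilon+\epsilon^{p}\log\frac1r\Big). \tag{16}$$

*Location of the cone tips.* Let $x\in(\mathcal K\times\{0\}\times\mathbb R^{k-1})\cap B_1$ and $s\in[r,1]$. Suppose $x'=(t',v',z')\in B_{s/2}(x)$ has $\operatorname{dist}(t',\mathcal K)+|v'|\ge\beta s$. We show that $x'$ is not an $(\epsilon,s)$-cone tip.

Put $R=\max(\ell_0(t'),|v'|)$. By the choice of $\kappa$, we have $8\epsilon s\le R\le s/2$ for small $\epsilon$. Hence the region
$$\Omega=\{R/2<|t-t'|<R,\ \ |v|<R,\ \ |z-z'|<R\}$$
lies in $B_{2s}(x')\setminus B_{2\epsilon s}(x')$. On $\Omega$ we have $|w-x'|\le3R$ and $|\ell_0(t)-\ell_0(t')|\le R/2$.

For each $t$ in this range we claim that
$$\int_{|v|<R}P[(t-t',v-v')]\,dv\ge cR^{N-2}.$$

- If $R=\ell_0(t')$, then $\alpha\ge cR^{-4}$ on $\Omega$, and the first term of (15) gives the claim.
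- If $R=|v'|$, then $|(v-v')^\perp|^2$ has mean $(1-\frac1N)R^2$ on each sphere $\{|v|=\rho\}$. The first block gives $\int_{|v|<R}\mu\,dv\ge cR^{N-4}$, since $\ell_0(t)\le2R$. The second term of (15) gives the claim.

By (1),
$$\theta(x',2s)-\theta(x',2\epsilon s)\ge cA_3\epsilon\,R^{2-n}R^{k+1}R^{N-2}=cA_3\epsilon .$$
This exceeds $\epsilon$ when $A_3$ is large.

Consequently all $(\epsilon,s)$-cone tips in $B_{s/2}(x)$ lie within $2\beta s$ of a $k$-plane. Any $k+2$ of them span a simplex of $(k+1)$-volume at most $C\beta s^{k+1}$. Symmetry would require volume at least $(\tau s)^{k+1}/(k+1)!$. Fixing $\beta$ small, we conclude that $x\in S^k_{\epsilon,r}$.

*Conclusion.* It follows that
$$\operatorname{Vol}\big(B_r(S^k_{\epsilon,r})\cap B_1\big)\ge cr^{1-\gamma}r^N=cr^{-\gamma}\,r^{n-k}.$$
Given $\Lambda\ge2C_2\epsilon$, choose $r$ by $\log(1/r)=\Lambda\epsilon^{-p}/(2C_2)$. By (16), the energy is at most $\Lambda$.

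Since $\log(1/r)\ge\epsilon^{-2}$, for small $\epsilon$ we have $r\le\frac14$ and $cr^{-\gamma}\ge r^{-\gamma/2}=\exp\big(\gamma\Lambda\epsilon^{-p}/(4C_2)\big)$. ∎

## 6. Riemannian metrics and other problems

Theorems A and B also hold in the setting of [W], that is, on a geodesic ball $B_{16}(o)$ with $|\sec|\le10^{-4}$ and injectivity radius at least $100$. Affine spans in $B_s(x)$ are read in normal coordinates at $x$. We check the Lipschitz inclusions and the volume bound.

Let $d_x$ be the distance from $x$, and let $\xi_x=\nabla(d_x^2/2)$. Hessian comparison gives $|\nabla\xi_x-I|\le Cd_x^2$. Testing stationarity with radial multiples of $\xi_x$ gives (1), with integrand $d_x^{-m-2}|\iota_{\xi_x}F_A|^2$ and an error at most $C\int_\sigma^\rho t\,\theta(x,t)\,dt$.

By Gronwall's inequality, $\theta(x,\rho)\le C\Lambda$ for $x\in B_4(o)$ and $\rho\le8$. So the error is at most $C\Lambda\rho^2$. Including a factor $e^{c\rho^2}$ in $\theta$ causes an error of the same size.

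For $o'\in B_1(o)$, take an orthonormal frame $e_i$ at $o'$. Put $o_i=\exp_{o'}e_i$ and $\varphi_i=\frac12(d_{o'}^2-d_{o_i}^2+1)$. Then $\nabla\varphi_i(o')=e_i$ and $|\nabla^2\varphi_i|\le C$. For small $\rho_0=\rho_0(n)$, the map $\varphi$ is a $(1+C\rho_0)$-bi-Lipschitz chart on $B_{20\rho_0}(o')$, and
$$|\varphi(w)-\varphi(x)-d\varphi_w\,\xi_x(w)|\le Cd_x(w)^2. \tag{17}$$

Let $Q$ be the pushforward under $\varphi$ of the form $v\mapsto|\iota_{(d\varphi)^{-1}v}F_A|^2\,dV$, restricted to this ball. Consider points of $S^k_{\epsilon,r}\cap B_{\rho_0}(o')$.

By (17), items 1 and 2 of Proposition 2.1 hold. Inequality (3) holds for $s\le\rho_0$ with an additional term $C\Lambda s^2$. The spanning conditions used in that proof are open, so they survive the change of chart when $\rho_0$ is small.

Discard the scales with $s>\rho_0$ or $C\Lambda s^2>\epsilon/2$. They have logarithmic measure at most $C(1+\Lambda/\epsilon)$, so item 3 follows as before.

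Sections 3 and 4 now apply in each of $C(n)$ charts covering $B_1(o)$. For Theorem B, add the estimates. For Theorem A, transfer the bounds on $\mathcal R$ to normal coordinates at $o$, which are uniformly bi-Lipschitz, and combine them by (4). Then compose the Kirszbraun extension with the projection onto $\overline B_1$ and with $\exp_o$.

Finally, §§2–4 use stationarity only through (1), and they work for any $0\le m\le n$. So Theorems A and B, with $p=\max\{m+2-k,2\}$, also hold for the strata defined in the same way by the density ratios of:

- stationary harmonic maps $u$ on Euclidean domains, with $m=n-2$ and $dQ[v]=|\partial_vu|^2\,dw$;
- stationary $m$-varifolds in Euclidean domains, with $Q$ the integral of the normal projections against the varifold.
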